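\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{\scshape Theorem}[section]
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\newtheorem{cor}[theorem]{\scshape Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\scshape Definition}
\newtheorem{example}[theorem]{\scshape Example}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mc}{\mathcal}
\newcommand{\DP}{\mathcal{DP}}
\newcommand{\ab}{\textsf{ab}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\lv}{lv}

\title{Equations with abelian predicates in hyperbolic groups}
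\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the hyperbolic groups, with or without torsion, in which equations with abelian predicates are decidable: they are those whose abelianisation has torsion-free rank at most one. The case of rank one was left open by Ciobanu and Garreta. More generally, equations in any hyperbolic group are decidable under linear constraints on the values of one homomorphism to $\Z$.

We show that the values of such a homomorphism on a solution set are effectively definable in existential linear arithmetic, extended by the orbits of finite index subgroups of $\SL_2(\Z)$. We then prove that this arithmetic is decidable, which generalises the theorem of Bel'tyukov and Lipshitz on addition and divisibility.
\end{abstract}

\maketitle

\section{Introduction}

Equations that are decidable on their own often cease to be so when their solutions must also satisfy a little arithmetic. The \emph{Diophantine Problem} $\DP(G)$ asks whether a finite system of equations has a solution in the group $G$. It is decidable in free groups \cite{Mak}, in torsion-free hyperbolic groups \cite{RS} and in all hyperbolic groups \cite{DG}. In free monoids, however, B\"uchi and Senger \cite{BS} showed that counting the occurrences of two letters leads to undecidability. Undecidability with a single count, the length, was recently announced by Li and by Gambhir \cite{Gam}; see Mansutti and Starchak \cite{MS} for another proof and for the attribution.

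Ciobanu and Garreta \cite{CG} introduced the corresponding problem $\DP(G,\ab)$ for groups, in which the image of a solution must satisfy given equations in the abelianisation of $G$. For hyperbolic $G$ they proved that it is decidable if the first Betti number $b_1(G)$ is $0$, and undecidable if $b_1(G)\geq2$. The remaining case is their Problem~3. Ciobanu, Gray and Levine \cite{CGL} have since proved decidability for free-by-cyclic groups with centre and $b_1=1$, including torus knot groups, and they record the hyperbolic case as open. We settle it for all hyperbolic groups. Our main results are:

\begin{thmletter}(Theorem \ref{thm:dichotomy})
Let $G$ be a hyperbolic group. Then $\DP(G,\ab)$ is decidable if and only if $b_1(G)\leq1$. The same criterion holds for constraints in any abelian quotient of $G$, with its torsion-free rank in place of $b_1(G)$.
\end{thmletter}

The positive half follows from a statement with no hypothesis on the abelianisation. To our knowledge it is new even for free groups.

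\begin{thmletter}(Theorem \ref{thm:hyp})
There is an algorithm which takes a hyperbolic group $G$, a homomorphism $\chi\colon G\to\Z$, a system of equations over $G$ with recognisable constraints, and a system of linear equations and inequalities in $\chi(X_1),\dots,\chi(X_n)$, and decides whether the two systems have a common solution.
\end{thmletter}

One cannot allow two homomorphisms, by \cite{CG}. According to \cite{Gam,MS}, one cannot allow rational constraints either, since these can confine the unknowns to positive words in a free group, where length is a homomorphism. The arithmetic behind Theorem B is the following.

\begin{thmletter}(Theorem \ref{thm:arith})
It is decidable whether a system of linear equations, linear inequalities and conditions $(f(x),g(x))\in d(x)\,\Gamma u$ has an integer solution. Here $f,g,d$ are affine forms, $d(x)\neq0$, $u\in\Q^2\setminus\{0\}$, and $\Gamma$ is any finite index subgroup of $\SL_2(\Z)$.
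\end{thmletter}

The main tool on the group side is the description of solution sets by automorphisms and proper quotients, due to Razborov \cite{Raz}, Kharlampovich and Myasnikov \cite{KM} and Sela \cite{Sel}, and to Reinfeldt and Weidmann \cite{RW} in the presence of torsion. We follow what the automorphisms do to $\chi$. A Dehn twist adds an arbitrary multiple of one value of $\chi$ to other values, which is a divisibility condition. Mapping class groups of surfaces contribute one further ingredient, the orbits of finite index subgroups of $\SL_2(\Z)$, and these subgroups need not be congruence subgroups. We also need the description to be computable for virtually free groups, and we prove this here. As in \cite{DGr,GW}, a decision procedure for equations and inequations tells a search when to stop.

Our starting point on the arithmetic side is the decidability of existential arithmetic with addition and divisibility, due to Bel'tyukov \cite{Bel} and Lipshitz \cite{Lip}. Lin and Majumdar \cite{LM} used it for certain quadratic word equations with length constraints. We follow Lipshitz's strategy of increasing systems and a local-to-global principle (see also \cite{DHMP}). The new point is that the non-congruence information in different constraints can be prescribed independently.

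Section \ref{sec:prelim} introduces the constraints, and Section \ref{sec:arith} proves Theorem C. Section \ref{sec:mcg} treats the action of mapping class groups on homology, which is applied to virtually free groups in Section \ref{sec:vf}. Theorems A and B are proved in Section \ref{sec:hyp}, and the last section lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Diophantine Problem with constraints}
A \emph{system of equations} over $G$ is a finite subset of $G*F(X_1,\dots,X_n)$. A \emph{solution} is a substitution of elements of $G$ for the $X_i$ which makes every member trivial. A subset of $G$ is \emph{recognisable} if it is a union of cosets of a finite index normal subgroup, and \emph{rational} if it is the image of a regular language. A recognisable or rational \emph{constraint} confines an unknown to such a set.

Let $\varphi\colon G\to A$ be an epimorphism onto an abelian group. In $\DP(G,\varphi)$ we are also given equations over $A$ which the $\varphi(X_i)$ must satisfy. When $\varphi$ is the abelianisation map, this is $\DP(G,\ab)$.

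\begin{theorem}[Dahmani and Guirardel \cite{DG}]\label{thm:DG}\leavevmode
\begin{enumerate}
\item There is an algorithm deciding systems of equations and inequations with rational constraints in a given finitely generated virtually free group.
\item From a hyperbolic group $G$ one can compute a finitely generated virtually free group $V$ and an epimorphism $p\colon V\to G$ with the following property. From a system $\mc E$ over $G$ one can compute finitely many systems over $V$, in the same unknowns and some auxiliary ones, whose solutions project under $p$ onto exactly the solution set of $\mc E$.
\end{enumerate}
\end{theorem}

These are Theorem 2 and Proposition 9.10 of \cite{DG}; see also \cite[Section 8]{CE}. In that proposition a constant is treated as an unknown with a prescribed value. Its lift is a uniform quasi-geodesic, so it ranges over a computable finite set.

\subsection{Orbit-definability}
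A \emph{form} is an affine function of $x=(x_1,\dots,x_n)$ with rational coefficients. We write $\Gamma(N)$ for the principal congruence subgroup of $\SL_2(\Z)$, and $\tau=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\begin{definition}
An \emph{orbit set} is a finite union of orbits in $\Q^2\setminus\{0\}$ of a finite index subgroup of $\SL_2(\Z)$. An \emph{orbit constraint} is a condition
\[d(x)\neq0\quad\text{and}\quad(f(x),g(x))\in d(x)\,O,\]
where $f,g,d$ are forms and $O$ is an orbit set. An \emph{orbit system} is a finite conjunction of linear equations, linear inequalities and orbit constraints in integer unknowns. A subset of $\Z^n$ is \emph{orbit-definable} if it is a finite union of projections of solution sets of orbit systems.
\end{definition}

A finite index subgroup has finitely many orbits of primitive vectors, and these can be computed from its coset table. So membership in an orbit set is decidable. Orbit sets are effectively closed under intersection, and also under the action of $\GL_2(\Q)$, which commensurates $\SL_2(\Z)$. The group $\Z u_1+\Z u_2\leq\Q$ takes only finitely many values as $(u_1,u_2)$ ranges over an orbit set.

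\begin{example}\label{ex:def}
For $a\neq0$, the divisibility $a\mid b$ says that $(b,a)\in aO$, where $O$ is the set of primitive vectors. If $\Gamma$ has finite index, the relation $v\in\Gamma u$ on $\Z^2$ is orbit-definable: either $u=v=0$, or $u,v\in dO$ for some $d>0$ and one of the $\Gamma$-orbits $O$ of primitive vectors.
\end{example}

\section{Linear arithmetic with orbit constraints}\label{sec:arith}

\textbf{Outline of the main proof.} A symbolic Euclidean algorithm first brings an orbit system into a reduced shape. We then show that a reduced system is solvable as soon as it is solvable at every prime, by choosing the unknowns one at a time. To satisfy a constraint on $(f,g)$, we make $f$ congruent modulo $Ng$ to a number $r$ which is chosen \emph{before} $g$. The constraint then becomes a congruence condition on $g$ modulo $Nr$.

\subsection{Reduced systems}
The \emph{level} $\lv(a)$ of a form is the largest $k$ such that $x_k$ occurs in it, or $0$ if $a$ is constant. An \emph{increasing family} assigns to each non-zero form $h$ a $\Q$-subspace $M_h$ of forms. If $h$ is constant, then $M_h$ is the whole space. Otherwise we require:
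\begin{itemize}
\item[(M1)] the elements of $M_h$ of level at most $\lv(h)$ are exactly the multiples of $h$;
\item[(M2)] $M_a\subseteq M_h$ whenever $0\neq a\in M_h$.
\end{itemize}
The variable $x_j$ is \emph{bound} for $h$ if $M_h$ contains a form of level $j$. For non-constant $h$, every form is congruent modulo $M_h$ to a unique form without bound variables, its \emph{normal form}. For constant $h$ the normal form is $0$.

\begin{definition}
A \emph{reduced system} consists of an increasing family, finitely many divisibilities $a\mid b$ (including $a\neq 0$) with $b\in M_a$, and finitely many orbit constraints $(f_i,g_i)\in d_i\Gamma u_i$. All forms have integer coefficients, the $u_i$ are primitive, $\Gamma$ is normal of finite index, and $\tau^N\in\Gamma\leq\Gamma(N)$ for some $N$. Moreover:
\begin{itemize}
\item[(R1)] for non-constant $h$, we have $d_i\in M_h$ if and only if $f_i,g_i\in M_h$;
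\item[(R2)] $1\leq\lv(g_i)<\lv(f_i)$, and $f_i$ is in normal form modulo $M_{g_i}$;
\item[(R3)] if $i\neq j$ and $g_i,g_j$ are proportional, then $f_i,f_j$ are not.
\end{itemize}
\end{definition}

Note that $\lv(d_i)<\lv(g_i)$. Indeed, $f_i,g_i\in M_{d_i}$, and $g_i$ is not a multiple of $d_i$ because $f_i\notin M_{g_i}$. Let $\mc K=\{x\in\Z^n\mid 1\leq x_1\leq\dots\leq x_n\}$.

\begin{lemma}\label{lem:reduce}
From an orbit system in $n$ unknowns one can compute finitely many orbit systems in fewer unknowns and finitely many reduced systems, such that it is solvable if and only if one of the former is solvable or one of the latter has a solution in $\mc K$.
\end{lemma}

\begin{proof}
We may split into finitely many cases. We may also \emph{discard} the solutions on finitely many hyperplanes, as they are described by systems in fewer unknowns.

\emph{Signs.} Fix the sign of every form in the orbit constraints. The integer points with these signs which satisfy the linear conditions form a computable finite union of sets $b+\mathbb Np_1+\dots+\mathbb Np_k$ with linearly independent $p_j$ \cite{GS}. Take the coefficients of the $p_j$ as new unknowns; we may assume $k=n$. In each form the non-zero coefficients now have the same sign. After discarding $x_j=0$ and splitting according to the order of the unknowns, the domain is $\mc K$. We may assume that $d\neq0$ and $(f,g)\neq(0,0)$ in each constraint.

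\emph{The family.} Call a subspace $M$ \emph{closed} if, for each constraint, $d\in M$ exactly when $f,g\in M$. For non-constant $h$, let $M_h$ be the smallest closed subspace containing $h$. Then (M2) and (R1) hold, and $M_h=\Q h$ unless $h$ is proportional to a form in the constraints. At a solution, $\Z f(x)+\Z g(x)$ is one of finitely many rational multiples of $\Z d(x)$. So by following the construction of $M_h$ we compute, for $a\in M_h$, an integer $\lambda\geq1$ such that
\begin{equation}\label{eq:lambda}
\lambda a(x)\in h(x)\Z\quad\text{for every solution }x.
\end{equation}
Such a $\lambda$ also exists for constant $h$. Suppose (M1) fails, so that $M_h$ contains some $a\notin\Q h$ with $\lv(a)\leq\lv(h)$. The coefficients of $h$ have the same sign, so $a/h$ is computably bounded on $\mc K$. By \eqref{eq:lambda} all solutions then lie on finitely many hyperplanes, and we discard them. So we may assume (M1).

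\emph{Euclid's algorithm.} Take a constraint $(f,g)\in dO$. Exchanging the coordinates if necessary, assume $g\neq0$, and discard $g(x)=0$. Write $f=f'+\bar f$ with $f'\in M_g$ and $\bar f$ in normal form. Choose $N'\geq1$ with $\tau^{N'}O=O$. By \eqref{eq:lambda} there are finitely many possible classes $j+N'\Z$, with $j\in\Q$, for $f'(x)/g(x)$. In the case given by $j$ we add the divisibility $N'g\mid f'-jg$. The constraint is then equivalent to $(\bar f+jg,g)\in dO$, that is, to $(\bar f,g)\in dO'$ for an orbit set $O'$. Property (R1) is preserved, by (M1) and (M2).

If $\bar f=0$, then $g/d$ takes finitely many values. Either $g$ and $d$ are proportional and we can evaluate the constraint, or we discard the whole case. If $\lv(\bar f)>\lv(g)$, then (R2) holds and we stop. Otherwise $\lv(\bar f)<\lv(g)$, and we exchange the coordinates and repeat. The process ends because the level of the second coordinate drops.

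\emph{Merging.} If two constraints violate (R3), rescale so that they read $(f,g)\in dO$ and $(f,g)\in d'O'$. Then $d/d'$ takes finitely many values. Either $d$ and $d'$ are proportional and we merge the constraints by intersecting orbit sets, or we discard the case.

Finally choose a normal subgroup $\Gamma$ of finite index preserving all the orbit sets, choose $N$ with $\tau^N\in\Gamma$, and replace $\Gamma$ by $\Gamma\cap\Gamma(N)$. Split into single orbits and rescale the forms.
\end{proof}

\subsection{Independence of orbits}
Let $\Gamma$ and $N$ be as in a reduced system. The first lemma is a form of Wohlfahrt's theorem \cite{Woh}.

\begin{lemma}\label{lem:approx}
Let $u$ be primitive and let $N\mid K$. If $v\equiv u\pmod N$ and no prime factor of $K$ divides $v$, then $\Gamma u$ contains a vector congruent to $v$ modulo $K$.
\end{lemma}

\begin{proof}
By normality we may take $u=(1,0)$. The image of $\Gamma$ in $\SL_2(\Z/K)=\prod\SL_2(\Z/p^e)$ contains each component of $\tau^N$ and its conjugates, so we can work in one factor. If $p\nmid N$, these conjugates generate the factor. If $p\mid N$, a conjugate of a power of $\tau^N$ fixing $(1,1)$ sends $u$ to $u+Nt(1,1)$, for any chosen $t$. This adjusts the first coordinate, which is a unit. A lower triangular conjugate then adjusts the second.
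\end{proof}

\begin{lemma}\label{lem:indep}
For $1\leq i\leq s$ let $u_i$ be primitive, and let $R_i(z)=\alpha_iz+\beta_i$ and $G_i(w)=\gamma_iw+\varepsilon_i$ have integer coefficients, with $K=\prod_i|\alpha_i\gamma_i|\neq0$. Suppose that
\begin{enumerate}
\item every $\gamma_l$ is a multiple of $N$ and of all $ND_{ij}$, where $D_{ij}=\alpha_i\beta_j-\alpha_j\beta_i\neq0$ for $i\neq j$;
\item $(\beta_i,\varepsilon_i)\equiv u_i\pmod N$, and no prime factor of $K$ divides $(\beta_i,\varepsilon_i)$.
\end{enumerate}
Then for infinitely many $z$ there is a residue class, modulo a divisor $\rho$ of $\prod_iR_i(z)\neq0$, on which $(R_i(z),G_i(w))\in\Gamma u_i$ for all $i$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:approx}, choose $(\beta_i',\varepsilon_i')\in\Gamma u_i$ congruent to $(\beta_i,\varepsilon_i)$ modulo $K$. Complete it to a basis of $\Z^2$ by a vector $(q_i,q_i')$. The number $q_i$ is coprime to $\beta_i'$ and can be changed by multiples of $\beta_i'$. So we may take the $q_i$ non-zero, pairwise coprime and coprime to $K$. The conjugates of powers of $\tau^K$ which fix $(q_i,q_i')$ show that
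\[(\beta_i',\varepsilon_i')+tK(q_i,q_i')\in\Gamma u_i\qquad(t\in\Z).\]
Put $z=Kz'$, where $\alpha_iz'\equiv(\beta_i'-\beta_i)/K\pmod{q_i}$ for all $i$, and where no $R_i(z)$ is zero. There are infinitely many such $z$. Each $R_i(z)$ is the first coordinate of one of the displayed vectors. Hence $(R_i(z),G_i(w_i))\in\Gamma u_i$ for some integer $w_i$.

Adding a multiple of $NR_i(z)$ to the second coordinate preserves the orbit. So it suffices to have $w\equiv w_i$ modulo
\[\rho_i=|NR_i(z)|/\gcd(NR_i(z),\gamma_i),\]
which divides $R_i(z)$. A prime $p$ dividing $\rho_i$ and $\rho_j$ would give $v_p(R_i(z)),v_p(R_j(z))>v_p(D_{ij})$ by (1). This is impossible, as $D_{ij}=\alpha_iR_j(z)-\alpha_jR_i(z)$. So the $\rho_i$ are pairwise coprime, and we take $\rho=\prod\rho_i$.
\end{proof}

\subsection{Main result for orbit systems}
Fix a reduced system. A \emph{$p$-solution} is a point of $\Z_p^n$ at which the divisibilities hold in $\Z_p$, each $d_i$ is non-zero, and each $(f_i,g_i)/d_i$ is a primitive vector of $\Z_p^2$ congruent to $u_i$ modulo $N$. These conditions are open.

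Let $\mc A$ be the set of non-zero forms occurring in the constraints. Let $S$ consist of the primes which are at most $|\mc A|$, or divide $N$, or divide a non-zero coefficient of a form in $\mc A$. For $p\notin S$ we have two sources of $p$-solutions.
\begin{itemize}
\item[(G1)] A point at which all forms of $\mc A$ are units is a $p$-solution. If $\xi_1,\dots,\xi_k$ make the forms of level at most $k$ units, they extend to such a point: each further coordinate has to avoid at most $|\mc A|<p$ residues.
\item[(G2)] Let $g$ be non-constant. A point at which the forms of $\mc A\cap M_g$ all have the same finite valuation, and the other forms of $\mc A$ are units, is a $p$-solution. This follows from (M1), (M2) and (R1).
\end{itemize}

\begin{proposition}\label{prop:local}
A reduced system has a solution in $\mc K$ if and only if it has a $p$-solution for every $p\in S$.
\end{proposition}

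\begin{proof}
Necessity holds because $\Gamma\leq\Gamma(N)$. For sufficiency, let $\mc B$ be the following finite set of non-zero forms. It contains the normal form of $a$ modulo $M_g$ whenever $a,g\in\mc A$ and $a\notin M_g$. For any two non-proportional forms of $\mc A$ with the same positive level, it also contains an integer combination which eliminates their top variable.

A \emph{$k$-box} is a pair $(\xi,m)$, with $\xi\in\Z^n$ and $m\geq1$, satisfying (B1)--(B4) below. Its \emph{points} are the $x\equiv\xi\pmod m$ with $x_j=\xi_j$ for $j\leq k$.
\begin{itemize}
\item[(B1)] The primes in $S$ divide $m$, and so do the prime factors of $a(\xi)$ for $a\in\mc A$ of level at most $k$.
\item[(B2)] For each prime $p\mid m$, the point $\xi$ is a $p$-solution, and $v_p(Na(\xi))<v_p(m)$ for all $a\in\mc A$.
\item[(B3)] $1\leq\xi_1\leq\dots\leq\xi_k$, and $b(\xi)\neq0$ for all $b\in\mc B$ of level at most $k$.
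\item[(B4)] All points of the box satisfy the orbit constraints with $\lv(g_i)\leq k$.
\end{itemize}
Condition (B2) passes to every point congruent to $\xi$ modulo $m$. To obtain a $0$-box, perturb the given $p$-solutions so that no form of $\mc A$ vanishes, and use the Chinese Remainder Theorem. An $n$-box gives a solution in $\mc K$. So it remains to pass from a $(k-1)$-box $(\xi,m)$ to a $k$-box. Let $\mc G$ contain one form from each proportionality class of forms of level $k$ in $\mc A$, and put $I=\{i\mid\lv(g_i)=k\}$.

\emph{Step 1: auxiliary lines.} For $g\in\mc G$, let $P_g$ be the affine space of points of $\Q^n$ which agree with $\xi$ in the first $k-1$ coordinates and annihilate $M_g$. It is parametrised by the \emph{free} coordinates, the $x_j$ with $j>k$ that are not bound for $g$. By (B3), no $a\in\mc A\setminus M_g$ vanishes identically on $P_g$. If $g_i\in\Q g$, then $f_i$ is non-constant on $P_g$ by (R2). Two such forms $f_i,f_j$ are not proportional on $P_g$. Otherwise some $f_i-\lambda f_j$ would have level less than $k$ and vanish at $\xi$, contrary to (R3) and (B3).

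Choose affine maps $\zeta_g\colon\Q\to P_g$ whose free coordinates at every $z\in\Z$ are integers congruent to those of $\xi$ modulo $m$. Put
\[\phi_{g,a}(z)=a(\zeta_g(z))\quad(a\in\mc A\setminus M_g),\qquad
R_i(z)=f_i(\zeta_g(z))/d_i(\xi)\quad(i\in I,\ g_i\in\Q g).\]
The admissible choices are Zariski dense, so we can arrange the following. Each $\phi_{g,a}$ is non-zero, and is constant only if $a$ is constant on $P_g$. Non-constant functions $\phi_{g,a},\phi_{g',a'}$ with $g\neq g'$ are not proportional. No two of the $R_i$ are proportional.

As $f_i$ contains no bound variable,
\begin{equation}\label{eq:Ri}
d_i(\xi)R_i(z)\equiv f_i(\xi)\pmod m\qquad(z\in\Z).
\end{equation}
Since $\lv(d_i)<k$, conditions (B1) and (B2) show that $Nd_i(\xi)\mid m$ and that $R_i$ has integer coefficients.

Write $a^0$ for the linear part of a form $a$. Choose $\theta_g\in\Q^n$, with first $k-1$ coordinates zero, such that $g^0(\theta_g)=1$ and $a^0(\theta_g)\neq0$ for all $a\in\mc A\cap M_g$. This is possible by (M1).

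\emph{Step 2: enlarging the modulus.} Choose a multiple $m'$ of $m$ such that each of the following numbers, if non-zero, is a unit at every prime not dividing $m'$:
\begin{itemize}
\item the coefficients of the $\zeta_g$ and the $\phi_{g,a}$, the coordinates of the $\theta_g$, and the $a^0(\theta_g)$;
\item the resultants of pairs of non-constant functions $\phi_{g,a},\phi_{g',a'}$;
\item the values $b(\xi)$ for $b\in\mc B$ of level less than $k$.
\end{itemize}
We also make $m'$ divisible by $Nd_l(\xi)D_{ij}$ for all $l\in I$ and all resultants $D_{ij}$ of distinct $R_i,R_j$. By (B1) and (G1) there is a point $\xi'$ of our box at which all forms of $\mc A$ are units at the primes dividing $m'$ but not $m$.

\emph{Step 3: the $k$th coordinate.} Let $x(w)$ be $\xi'$ with $m'w$ added to its $k$th coordinate, and put $G_i(w)=g_i(x(w))/d_i(\xi)$ for $i\in I$. We check the hypotheses of Lemma \ref{lem:indep}. Hypothesis (1) holds by Step 2, and all prime factors of $K$ divide $m'$. At a prime $p\mid m$, the vector $(R_i(0),G_i(0))$ is congruent modulo $pN$ to $(f_i(\xi),g_i(\xi))/d_i(\xi)$, by \eqref{eq:Ri} and (B2). At the other primes dividing $m'$, the number $G_i(0)$ is a unit. So (2) holds.

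We obtain $z$, with all $\phi_{g,a}(z)\neq0$, and a class of $w$ modulo $\rho$ on which
\begin{equation}\label{eq:orbit}
(R_i(z),G_i(w))\in\Gamma u_i\qquad(i\in I).
\end{equation}
We claim that on a smaller residue class we also have:
\begin{equation}\label{eq:coprime}
\text{no prime }p\nmid m'\text{ divides both }g(x(w))\text{ and some }\phi_{g,a}(z),\text{ for any }g\in\mc G.
\end{equation}
Only finitely many primes $p\nmid m'$ divide some $\phi_{g,a}(z)$. If such a $p$ does not divide $\rho$, choose $w$ modulo $p$ so that all forms in $\mc G$ are units. If $p\mid\rho$, then $p\mid R_i(z)$ for some $i$. By Step 2, $p$ then divides $\phi_{g,a}(z)$ only for $g\in\Q g_i$. For that $g$ we have $p\nmid g(x(w))$, because the vector in \eqref{eq:orbit} is primitive. This proves the claim. Fix $w$ in the smaller class, so large that $x=x(w)$ satisfies (B3) for $k$ and no form in $\mc G$ vanishes at $x$.

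\emph{Step 4: the new primes.} Let $p\nmid m'$ be a prime dividing $g(x)$ for some $g\in\mc G$. This $g$ is unique, since otherwise $p$ would divide $b(\xi)$ for some $b\in\mc B$ of level less than $k$. Put
\[\xi^{(p)}=\zeta_g(z)+g(x)\theta_g\in\Z_p^n,\qquad e_p=v_p(g(x)).\]
We have $g(\xi^{(p)})=g(x)$, so $\xi^{(p)}$ agrees with $x$ in the first $k$ coordinates. For $a\in\mc A\cap M_g$, the value $a(\xi^{(p)})=g(x)a^0(\theta_g)$ has valuation $e_p$. For the other $a\in\mc A$,
\begin{equation}\label{eq:newp}
a(\xi^{(p)})\equiv\phi_{g,a}(z)\pmod{p^{e_p}},
\end{equation}
and this is a unit by \eqref{eq:coprime}. So $\xi^{(p)}$ is a $p$-solution by (G2).

Let $m''=m'\prod p^{e_p+1}$, the product being over these primes. Choose $\xi''\in\Z^n$ with the same first $k$ coordinates as $x$, congruent to $x$ modulo $m'$ and to each $\xi^{(p)}$ modulo $p^{e_p+1}$. Then (B1)--(B3) hold for $(\xi'',m'')$, and (B4) is inherited when $\lv(g_i)<k$.

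Finally let $i\in I$, and let $y$ be a point of $(\xi'',m'')$. Then $d_i(y)=d_i(\xi)$ and $g_i(y)=d_i(\xi)G_i(w)$. Moreover,
\[f_i(y)\equiv d_i(\xi)R_i(z)\pmod{Ng_i(y)}.\]
This holds at the primes dividing $m$ by \eqref{eq:Ri} and (B2), and at the new primes dividing $g_i(y)$ by \eqref{eq:newp}. No other prime divides $Ng_i(y)$. So $(f_i(y),g_i(y))/d_i(y)$ is the image of the vector \eqref{eq:orbit} under a power of $\tau^N$, and it lies in $\Gamma u_i$. Thus $(\xi'',m'')$ is a $k$-box.
\end{proof}

\begin{theorem}\label{thm:arith}
It is decidable whether an orbit system has a solution.
\end{theorem}

\begin{proof}
Induct on the number of unknowns, using Lemma \ref{lem:reduce} and Proposition \ref{prop:local}. The existence of a $p$-solution is a first-order statement about the valued field $\Q_p$, whose theory is decidable uniformly in $p$ \cite{AK}.
\end{proof}

\section{Mapping class groups acting on homology}\label{sec:mcg}

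Let $E$ be a free abelian group of finite rank. A \emph{block} is a subgroup of $\GL(E)$ of one of two kinds. The first consists of the transvections $v\mapsto v+t\phi(v)c$, $t\in\Z$, for fixed $c\in E$ and $\phi\in\Hom(E,\Z)$ with $\phi(c)=0$. The second is a finite index subgroup of $\SL_2(\Z)$, acting on a summand of rank two and trivially on a complement.

A group $P\leq\GL(E)$ is \emph{tame} if it is given as a finite union of finite products of blocks and single elements, all contained in $P$. A block of the first kind sends $x\in\Hom(E,\Z)$ to $x+s\phi$, where $s$ is any multiple of $x(c)$. So by Example \ref{ex:def}, the relation $\{(x,x\circ A)\mid A\in P\}$ is orbit-definable when $P$ is tame.

\begin{lemma}\label{lem:tame}\leavevmode
\begin{enumerate}
\item Given a finitely presented tame group $P$ and generators of a finite index subgroup $P'$, one can exhibit $P'$ as a tame group.
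\item Let $U\leq P$ be nilpotent of class at most two, with generators $g_1,\dots,g_r$ which are products of commuting transvections lying in $P$. Then $U$ lies in a finite product of blocks contained in $P$.
\item The groups $\GL_r(\Z)$ and $\Sp_{2g}(\Z)$, and the stabiliser of a primitive vector in $\GL_r(\Z)$, are tame.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Coset enumeration computes the action of $P$ on $P/P'$. Since $P'$ is a finite union of cosets of its normal core, we may assume $P'$ normal. Write each block as a finite union of cosets of its intersection with $P'$, which is again a block. Move all single elements to the right by conjugation. Then $P$ is a finite union of sets $DA$, where $D$ is a product of blocks in $P'$ and $A\in P$. Keep those with $A\in P'$.

(2) Every element of $U$ has the form $\prod_ig_i^{k_i}\prod_{i<j}[g_i^{k_{ij}},g_j]$, and each $\langle g_i\rangle$ lies in a product of blocks.

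(3) A bounded number of coordinate copies of $\SL_2(\Z)$ clear the first column and row of a matrix, so $\GL_r(\Z)$ is tame by induction. The stabiliser of a primitive vector is $\Z^{r-1}\rtimes\GL_{r-1}(\Z)$, and its first factor is a product of blocks.

For $\Sp_{2g}(\Z)$, take a symplectic basis $e_1,f_1,\dots,e_g,f_g$ and the blocks $\SL_2(\Z)$ on the planes $\langle e_i,f_i\rangle$. Two blocks bring the part of a vector in planes $1$ and $i$ to the form $ae_1+be_i$. The fixed symplectic map $e_1\mapsto e_1+f_i$, $e_i\mapsto e_i+f_1$, followed by the same two blocks, turns it into $\gcd(a,b)(e_1+e_i)$. Another fixed map sends $e_1+e_i$ to $e_1$. So a bounded product takes any primitive vector to $e_1$. The stabiliser of $e_1$ is $U\rtimes\Sp_{2g-2}(\Z)$, with $U$ a Heisenberg group. Writing $t_c$ for the symplectic transvection along $c$, the group $U$ is generated by $t_{e_1}$ and the $t_{c+e_1}t_c^{-1}$ with $c\in\{e_2,f_2,\dots,e_g,f_g\}$. Apply (2) and induct.
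\end{proof}

Let $\Sigma$ be a compact connected surface, possibly non-orientable, with boundary components $\partial_1,\dots,\partial_n$, where $n\geq1$. Let $*$ contain one point of each. The group $\Mod(\Sigma)$ of mapping classes fixing the boundary pointwise acts on $E=H_1(\Sigma,*;\Z)$, and Dehn twists act as transvections. We use standard facts from \cite{FM,Kor}.

\begin{proposition}\label{prop:mcg}
Given generators of a finite index subgroup $M\leq\Mod(\Sigma)$, the relation $\{(x,x\circ\mu)\mid\mu\in M\}$ on $\Hom(E,\Z)$ is effectively orbit-definable.
\end{proposition}

\begin{proof}
Let $P$ be the image of $\Mod(\Sigma)$ in $\GL(E)$. By Lemma \ref{lem:tame}(1), it suffices to show that $P$ is tame and to compute a presentation of it.

Let $\Sigma'\subset\Sigma$ have one boundary component and planar complement. Then $\Mod(\Sigma)$ is the product of $\Mod(\Sigma')$ and the kernel of capping $\partial_2,\dots,\partial_n$ by discs. Cap them one at a time. By the Birman exact sequence, each successive kernel is generated by a boundary twist and by slides of the boundary along orientation-preserving loops. The group of these loops is generated by finitely many two-sided simple loops and squares of one-sided simple loops. The corresponding slides are products of commuting Dehn twists.

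The image $U$ of the whole kernel acts trivially on the successive quotients of
\[0\leq\langle\partial_2,\dots,\partial_n\rangle\leq H_1(\Sigma)\leq E.\]
So it is nilpotent of class at most two, and Lemma \ref{lem:tame}(2) applies. We have $P=U\rtimes P_0$, where the image $P_0$ of $\Mod(\Sigma')$ acts on the summand $H_1(\Sigma')$ and trivially on a complement.

If $\Sigma$ is orientable, then $P_0=\Sp_{2g}(\Z)$. Otherwise $H_1(\Sigma')=\Z^g$, and its boundary class is $2c$ with $c$ primitive. So $P_0$ lies in the stabiliser $\Z^{g-1}\rtimes\GL_{g-1}(\Z)$ of $c$. Every automorphism of the first homology of the closed surface which preserves the mod $2$ intersection form is induced by a homeomorphism \cite{MP,GP}. Hence $P_0$ projects onto a finite index subgroup of $\GL_{g-1}(\Z)$. For $g\geq2$, sliding $\partial\Sigma'$ along a non-separating two-sided curve gives a non-zero element of $P_0\cap\Z^{g-1}$. This intersection is normal in $P_0$, so it has finite index in $\Z^{g-1}$. Thus $P_0$ has finite index in the stabiliser.

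In both cases $P_0$ is tame by Lemma \ref{lem:tame}, and it has a computable presentation. So $P$ is tame. A finitely generated unipotent matrix group also has a computable presentation, and therefore so does $U\rtimes P_0$.
\end{proof}

\section{Virtually free groups}\label{sec:vf}

In this section $V$ is a finitely generated virtually free group which is not virtually cyclic, and $\chi\colon V\to\Z$ is a homomorphism. We fix a free normal subgroup $F$ of finite index $N$, a basis of $F$, and the projection $\pi\colon V\to Q=V/F$. The group $V$ acts cocompactly and without inversions on a locally finite tree $T$, with finite stabilisers. We write $\ell(g)$ for translation length in $T$.

\textbf{Outline of the main proof.} Using a splitting of the group defined by the equations, we move each solution by an automorphism until it either kills an element of a finite list or is short compared with certain elements $r$. For a JSJ splitting, a limiting argument shows that short solutions also kill an element of a finite list. Our notion of shortness is existential, so a correct list can be recognised. We then pass to proper quotients.

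\subsection{Preliminaries on limit groups}

\begin{definition}
An \emph{instance} is a finitely presented group $L$ with homomorphisms $\iota\colon V\to L$ and $\omega\colon L\to Q$ such that $\omega\iota=\pi$. We put
\[\Sol(L)=\{h\colon L\to V\mid h\iota=\mathrm{id},\ \pi h=\omega\},\qquad X(L)=\{\chi h\mid h\in\Sol(L)\}.\]
We view $X(L)$ as a subset of $\Z^n$ by evaluating on generators. For $b\in\ker\omega$, we write $L/b$ for the instance obtained by adding the relation $b=1$. We call $L$ a \emph{limit instance} if for each finite set of non-trivial elements there is a solution killing none of them.
\end{definition}

A finitely generated fully residually free group is finitely presented, and its subgroups without non-abelian free subgroups are free abelian of finite rank \cite{KM,Sel}. In a limit instance this applies to $\ker\omega$ and its finitely generated subgroups. In particular, all finitely generated subgroups of a limit instance are finitely presented.

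Let $A$ be a virtually abelian subgroup of a limit instance, and let $A_0=A\cap\ker\omega$. Every solution $h$ maps $A_0$ onto a cyclic subgroup of $F$ normalised by $h(A)$. It follows that each element of $A$ acts on $A_0$ by $\pm1$. The centraliser of $A_0$ in $A$ is centre-by-finite, so its torsion elements form a finite normal subgroup. The quotient of $A$ by this subgroup is $\Z^n$ or $\Z^n\rtimes\{\pm1\}$.

\begin{lemma}\label{lem:noeth}
Descending chains of solution sets of quotients of an instance $L$ stabilise. Moreover, $\Sol(L)$ is the union of the solution sets of finitely many quotients which are limit instances.
\end{lemma}

\begin{proof}
As $V$ is linear, the topology on $\Sol(L)$ generated by the closed sets $\{h\mid h(b)=1\}$ is Noetherian. For each irreducible component $Y$, the group $L_Y=L/\bigcap_{h\in Y}\ker h$ has solution set $Y$. By irreducibility, any finite set of its non-trivial elements survives under some $h\in Y$. So the kernel of $\omega$ in $L_Y$ is finitely generated and fully residually free, and $L_Y$ is finitely presented.
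\end{proof}

We quote two further results.

\begin{theorem}[{\cite[Section 9.2]{GL}}]\label{thm:JSJ}
Let $H$ be finitely generated and fully residually a fixed hyperbolic group. Suppose $H$ does not split over a finite group relative to a family $\mc H$ of subgroups. Then $H$ has a JSJ tree over virtually abelian subgroups relative to $\mc H$. Each vertex group is universally elliptic, virtually abelian, or quadratically hanging with finite fibre.
\end{theorem}

Here \emph{universally elliptic} means elliptic in every splitting over virtually abelian groups relative to $\mc H$. The JSJ tree has universally elliptic edge groups, and its vertex groups are elliptic in every other such splitting with universally elliptic edge groups. A quadratically hanging group is an extension of the fundamental group of a compact hyperbolic $2$-orbifold by its fibre. Its incident edge groups, and its intersections with conjugates of members of $\mc H$, map to finite subgroups or into boundary subgroups.

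\begin{theorem}[{\cite{Gui}}]\label{thm:approx}
Let a finitely presented group act minimally on an $\mathbb R$-tree, with arc stabilisers satisfying the ascending chain condition. Then its length function is a limit of length functions of simplicial actions in which each edge stabiliser has a normal subgroup fixing an arc of the $\mathbb R$-tree, with finitely generated free abelian quotient.
\end{theorem}

\subsection{Decompositions and moves}
A \emph{decomposition} of an instance $L$ identifies it with the fundamental group of a finite graph $\Lambda$ of finitely presented groups $L_u$, based at a vertex $u_0$ whose group contains $\iota(V)$. We do not require the edge maps to be injective. Consequently the decompositions of the types below can be enumerated by Tietze transformations.

A maximal subtree lets us define $\omega$ on all vertex groups and edges. A solution is then described by homomorphisms $h_u\colon L_u\to V$ and elements $h_e\in V$, compatible with $\iota$ and $\omega$. For an edge $e$ from $u$ to $u'$ and $c$ in its group, they satisfy $h_eh_{u'}(c)h_e^{-1}=h_u(c)$. Elements of $\Hom(L,\Z)$ are described in the same way.

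We use two special kinds of vertices $u\neq u_0$. In both, $L_u$ is given with a finite normal subgroup $Z$ on which $\omega$ is injective, and we put $\bar L_u=L_u/Z$.

At a \emph{toral} vertex, $\bar L_u$ is $\Z^n$ or $\Z^n\rtimes\{\pm1\}$ with $n\geq2$. The images of the incident edge groups meet $\Z^n$ inside $0\times\Z^{n-2}$.

At an \emph{orbifold} vertex, $\bar L_u=\pi_1(\mc O)$ for a compact hyperbolic $2$-orbifold $\mc O$, possibly with mirrors. From the underlying surface remove a collar of its boundary, discs around the cone points, and one further disc. This leaves a compact surface $\Sigma$. Join the base point on the last boundary circle to the other base points by arcs $\gamma_j$. Via $\gamma_j$, each removed piece defines a \emph{local subgroup} of $\pi_1(\mc O)$. Every finite or boundary subgroup is conjugate into a local subgroup. We require each incident edge group to map into one.

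\begin{definition}
A decomposition is
\begin{itemize}
\item \emph{terminal} if $\iota$ is an isomorphism onto $L_{u_0}$ and all other vertex groups and all edge groups are finite;
\item \emph{toral} if it has a designated toral vertex;
\item \emph{quadratic} if it has a designated connected subgraph $\Lambda_0$, with some designated orbifold vertices, and for each edge $e$ of $\Lambda_0$ an element $c_e\in\ker\omega$ of the edge group which every generator of that group centralises or inverts. The other vertices of $\Lambda_0$ are called \emph{rigid}.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:terminal}
Given a terminal decomposition of $L$, the set $X(L)$ is effectively orbit-definable.
\end{lemma}

\begin{proof}
Conjugating $h_u$ by an element of $F$ and adjusting the $h_e$ does not change the solution, for $u\neq u_0$. Finite subgroups fix vertices of $T$, so we may take all the $h_u$ from a computable finite list. The $h_e$ then vary independently, each over the elements of a coset of $F$ which conjugate one given tuple to another. Such a set is rational, with a computable automaton, because by hyperbolicity the prefixes of a geodesic conjugator take the tuple through tuples of computably bounded length. Its image under $\chi$ is a computable finite union of arithmetic progressions.
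\end{proof}

We now define automorphisms of $L$, called \emph{moves}, which preserve $\iota$ and $\omega$. At a toral or orbifold vertex, $\omega$ induces $\bar\omega\colon\bar L_u\to\omega(L_u)/\omega(Z)$, and $L_u$ is the fibre product of $\bar L_u$ and $\omega(L_u)$ over this quotient. So an automorphism $\mu$ of $\bar L_u$ preserving $\bar\omega$ has a unique lift $\tilde\mu$ preserving $\omega$. Suppose $\mu$ acts on the image of each incident edge group as conjugation by some $w_e\in\ker\bar\omega$. Then $\tilde\mu$ acts on that edge group as conjugation by the lift $\tilde w_e\in\ker\omega$. We obtain a move which replaces $h_u$ by $h_u\tilde\mu$, and $h_e$ by $h_u(\tilde w_e)h_e$ for the edges leaving $u$.

\emph{Toral moves.} Let $\mu\in\Gamma(2N)$ act on the first two coordinates of $\Z^n$, fixing the factor $\{\pm1\}$ if present. It preserves $\bar\omega$. It fixes the image of an incident edge group unless that image contains an element $(v,-1)$, and in that case we take $w_e=(\mu v-v)/2\in N\Z^n$. If $\bar L_u=\Z^n$, the move acts on $x\in\Hom(L,\Z)$ by changing two coordinates of $x|_{L_u}$ by the transpose of $\mu$. Otherwise every $x$ vanishes on $L_u$ and is unchanged.

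\emph{Orbifold moves.} Let $M_u$ be the kernel of the action of $\Mod(\Sigma)$ on the finite set of morphisms from the groupoid $\pi_1(\Sigma,*)$ to $\omega(L_u)/\omega(Z)$. It has finite index and computable generators. Each $\mu\in M_u$, extended by the identity, preserves $\bar\omega$. It acts on the $j$th local subgroup as conjugation by $\mu(\gamma_j)\gamma_j^{-1}\in\ker\bar\omega$. Given $x\in\Hom(L,\Z)$, define $\hat x$ on $H_1(\Sigma,*)$ to be $x$ on loops and $0$ on the $\gamma_j$. The image of $x$ under the move is a linear function of $x$ and $\hat x\circ\mu$.

\emph{Twists.} If $e$ is an edge of $\Lambda_0$ leaving $u$ and all generators of its group centralise $c_e$, we may replace $h_e$ by $h_u(c_e)^th_e$ for any $t\in\Z$. This adds $t\,x(c_e)$ to the value of $x$ on $e$.

For a toral decomposition, let $\mc M$ be the set of toral moves. For a quadratic one, let $\mc M$ consist of the products of one move at each orbifold vertex, followed by one twist at each edge where twists are defined. By Example \ref{ex:def} and Proposition \ref{prop:mcg}, in both cases
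\begin{equation}\label{eq:moves}
\{(x,x\circ\sigma)\mid x\in\Hom(L,\Z),\ \sigma\in\mc M\}\quad\text{is effectively orbit-definable.}
\end{equation}

\subsection{Normalising solutions}

\begin{lemma}\label{lem:toral}
From a toral decomposition one can compute a finite set $B_0\subset\ker\omega$ such that, for every solution $h$, some $h\sigma$ with $\sigma\in\mc M$ kills an element of $B_0$. The elements of $B_0$ have infinite order in the toral vertex group.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in\ker\omega$ lift $N$ times the first two basis vectors of $\Z^n$. Their images under $h$ commute in $F$, so $h$ kills $v_1^iv_2^j$ for some primitive $(i,j)$. Take for $B_0$ one such element from each $\Gamma(2N)$-orbit of primitive vectors.
\end{proof}

Now fix a quadratic decomposition, and generators $s_1,\dots,s_k$ for the image $H$ of $\pi_1(\Lambda_0)$ in $L$. We define a finite set $\mc R$. For each rigid vertex, it contains the generators of the vertex group and their pairwise products. For each boundary component of each $\mc O$, it contains a \emph{boundary element}: a lift of a generator of the translation subgroup of the boundary subgroup, which is $\Z$ or $D_\infty$.

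\begin{definition}
A solution $h$ is \emph{$C$-short} if there are cyclically reduced words $y_r\in F$ conjugate in $V$ to $h(r^N)$, for $r\in\mc R$, and an element $g\in V$, with the following property. Each $g^{-1}h(s_i)g$ is a product of at most $C$ factors, and each factor or its inverse is a generator of $V$ or a prefix of some $y_r$.
\end{definition}

Being cyclically reduced and being a prefix can be expressed by equations with rational constraints and disjunctions. So can being $C$-short. The orbifold part of the next proof uses tracks \cite{Dun}, in the spirit of the classical solution of quadratic equations by surfaces \cite{Cul}.

\begin{lemma}\label{lem:short}
From a quadratic decomposition one can compute an integer $C$ and a finite set $B_0\subset\ker\omega$ such that, for every solution $h$, some $h\sigma$ with $\sigma\in\mc M$ is $C$-short or kills an element of $B_0$. Each element of $B_0$ is some $c_e$ or has infinite order in an orbifold vertex group.
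\end{lemma}

\begin{proof}
In this proof \emph{bounded} means bounded by a number computable from the data and independent of $h$. Put in $B_0$ the $c_e$ and the $N$th powers of the boundary elements. Moves preserve their conjugacy classes, so we may assume that $h$ kills none of them. Their images are then hyperbolic in $T$.

Call a segment of $T$ \emph{elementary} if it lies in an edge, or if for some $r\in\mc R$ it lies in the axis of a $V$-conjugate of $h(r)$ and has length at most $\ell(h(r))$. Let $\delta(p,q)$ be the least number of elementary segments covering $[p,q]$. This function is $V$-invariant, satisfies the triangle inequality, and is monotone under inclusion of segments. Moves do not change it.

It suffices to find, after a move, a point $p$ with all $\delta(p,h(s_i)p)$ bounded. Indeed, fix a vertex $o$. An elementary segment in an axis is covered by two translates of some $[o,y_ro]$. By the Morse lemma, each point of $[o,y_ro]$ is boundedly close to $yo$ for a prefix $y$ of $y_r$. Take $g$ with $go$ boundedly close to $p$. Following the segments which cover $[p,h(s_i)p]$ then writes $g^{-1}h(s_i)g$ as a bounded product of the required kind.

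We first find, for each vertex $u$ of $\Lambda_0$, a point $p_u$ such that $\delta(p_u,h_u(a)p_u)$ is bounded for all generators $a$ of $L_u$.

\emph{Rigid vertices.} For a generator $a_i$, let $A_i$ be the axis or fixed subtree of $h_u(a_i)$. If $A_i\cap A_j=\emptyset$, the bridge between them lies in the axis of $h_u(a_ia_j)$ and is shorter than its translation length, so it is elementary. If the $A_i$ meet pairwise, let $p_u$ be a common point. Otherwise let $p_u$ be an interior point of a bridge, say between $A_1$ and $A_2$. The segment from $p_u$ to any $A_i$ then lies in the bridge from $A_i$ to $A_1$ or to $A_2$. In either case $\delta(p_u,h_u(a_i)p_u)\leq3$.

\emph{Orbifold vertices.} We use the change of coordinates principle. Consider properly embedded $1$-manifolds in the underlying surface of $\mc O$, with a bounded number of components, which avoid cone points, corners and ends of mirrors. Up to $\Mod(\Sigma)$ and orbifold isotopy, such a $1$-manifold is determined by the labelled pieces obtained by cutting along it and by their gluing pattern. So there are finitely many classes, with computable representatives. The same is true for the finite index subgroup $M_u$.

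The group $\pi_1(\mc O)$ acts on the subtree fixed by $h_u(Z)$. Triangulate $\mc O$ and construct an equivariant map $f$ from its universal cover $\tilde{\mc O}$ to this subtree, as in \cite{Dun}. Vertices go to vertices fixed by their stabilisers, and each boundary line is mapped monotonically onto the corresponding axis. The preimage $\mc C$ of the midpoints of edges is an invariant properly embedded $1$-manifold. Its components have stabilisers which are elliptic in $T$.

Suppose some component is non-compact. Then it is stabilised by an element $\gamma\in L_u$ of infinite order, and $h_u(\gamma^N)=1$. After a move, its image in $\mc O$ is isotopic to a member of a computable finite list. We put one such $\gamma^N$ in $B_0$ for each member with non-compact lifts, and this case is finished.

So assume all components are circles or compact arcs. The circles bound discs of uniformly bounded size, and we delete the interiors of the outermost ones. By monotonicity, each arc joins two different boundary lines. Suppose two arcs join the same lines $l,l'$. They bound a compact strip with a side $J\subset l$. Let $r$ be the generating translation of $l$. We claim that $f(J)$ is shorter than $\ell(h_u(r))$. Otherwise an $r^{\pm1}$-translate of one of the two arcs starts in $J$. It cannot leave the strip, so it ends on $l'$, and $rl'=l'$. This is impossible in a hyperbolic orbifold. Thus $f(J)$ is elementary.

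For each pair of boundary lines keep only the outermost arcs joining them, and call the resulting invariant system $\mc C'$. In a finite surface cover $S$ of $\mc O$, it gives disjoint essential arcs, at most two in each isotopy class. Their number is bounded in terms of the Euler characteristic of $S$. So after a move, the image of $\mc C'$ in $\mc O$ is isotopic to a member of a computable finite list. Hence some complementary region $\Omega$ of $\mc C'$ is separated from $a\Omega$ by boundedly many arcs of $\mc C'$, for every generator $a$.

A region which is not a strip meets $\mc C$ only in its frontier, so $f$ maps it within distance $1/2$ of a vertex. A strip is mapped within distance $1/2$ of the vertices of the elementary segment $f(J)$. So the image of every closed region has $\delta$-diameter at most $3$. Any $p_u\in f(\Omega)$ now has the required property.

\emph{Edges.} Let $e$ go from $u$ to $u'$ in $\Lambda_0$. The points $p_u$ and $h_ep_{u'}$ are both moved a bounded $\delta$-distance by $h_u(c_e)$ and by the generators of the edge group. The segment from a point to its image under $h_u(c_e)$ contains its projection to the axis and a fundamental segment of the axis. So both points are $\delta$-boundedly close to their projections $q,q'$, and segments of the axis of length at most $\ell(h_u(c_e))$ have bounded $\delta$-length.

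If all generators centralise $c_e$, a twist brings $q'$ within distance $\ell(h_u(c_e))$ of $q$. Otherwise some generator reflects the axis, and both $q$ and $q'$ are $\delta$-boundedly close to the centre of this reflection. In either case $\delta(p_u,h_ep_{u'})$ is bounded.

Each $s_i$ is a fixed product of vertex generators and edges along a loop in $\Lambda_0$. The triangle inequality now gives the point $p$.
\end{proof}

\subsection{Main result for virtually free groups}

\begin{definition}
A \emph{certificate} for $L$ is either a terminal decomposition, or a toral or quadratic decomposition together with a finite set $B$, where $B_0\subseteq B\subset\ker\omega$, such that
\begin{enumerate}
\item no element of $B$ is killed by all solutions;
\item in the quadratic case, every $C$-short solution kills an element of $B$.
\end{enumerate}
Here $B_0$ and $C$ are given by Lemmas \ref{lem:toral} and \ref{lem:short}.
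\end{definition}

Both conditions can be checked by Theorem \ref{thm:DG}(1). Moves permute $\Sol(L)$, so a non-terminal certificate gives
\begin{equation}\label{eq:rec}
X(L)=\Big\{x\in\Hom(L,\Z)\ \Big|\ x\circ\sigma\in\bigcup_{b\in B}X(L/b)\text{ for some }\sigma\in\mc M\Big\}.
\end{equation}

\begin{proposition}\label{prop:cert}
Every limit instance has a certificate.
\end{proposition}

\begin{proof}
Identify $V$ with $\iota(V)$. Finite subgroups of $L$ have order at most $N$. By accessibility (see \cite[Section 3.3]{GL}), $L$ has a splitting over finite groups relative to $V$ in which no vertex group splits further in this way. If it is terminal we are done. Otherwise some vertex group $H$ either properly contains $V$, or is one-ended and contains no conjugate of $V$. In both cases \emph{no solution is injective on $H$}.

Refine the splitting by the JSJ decomposition of $H$ from Theorem \ref{thm:JSJ}, relative to $V$ if $V\leq H$, and let $\Lambda_0$ be the inserted subgraph. Its edge groups are infinite and virtually abelian. If $V\leq H$, then $V$ lies in a universally elliptic vertex group, since it is neither virtually abelian nor contained in a quadratically hanging group. As $\ker\omega$ is torsion-free, $\omega$ is injective on finite subgroups.

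Suppose some vertex group $A$ of $\Lambda_0$ is virtually abelian and not universally elliptic. Let $\Z^n$ or $\Z^n\rtimes\{\pm1\}$ be its quotient by a finite group. Let $P\leq\Z^n$ be generated by the intersections of $\Z^n$ with the images of the incident edge groups. The preimage of $P$ is virtually generated by commuting universally elliptic subgroups, so it is universally elliptic. Hence $P$ has rank less than $n$. If its rank were $n-1$, then $A$ would act non-trivially on a line, with the incident edge groups elliptic and with edge stabilisers commensurable with the preimage of $P$. Refining by this action would give a splitting with universally elliptic edge groups in which $A$ is not elliptic, which is impossible. So $P$ has rank at most $n-2$, the vertex is toral, and $B=B_0$ gives a certificate.

Otherwise we have a quadratic decomposition, with the quadratically hanging vertices as orbifold vertices and with $c_e\neq1$. Every element of $\mc R$ is universally elliptic in $H$. For rigid vertices this is immediate. Each boundary subgroup of an orbifold contains the image of an incident edge group with finite index, since otherwise an arc ending on that boundary component would split $H$ over a finite group (see \cite[Section 5.1]{GL}). This covers the boundary elements.

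The elements of $B_0$ are non-trivial, so (1) holds for every finite set $B\supseteq B_0$ of non-trivial elements of $\ker\omega$. Suppose no such set satisfies (2). Then there are $C$-short solutions $h_n$ such that each non-trivial element of $L$ is killed by only finitely many of them. Put $\lambda_n=1+\max_{r\in\mc R}\ell(h_n(r))$, with $\lambda_n=1$ if $\mc R$ is empty. The length of a cyclically reduced word is comparable with its translation length. So after conjugating $h_n$, all the $h_n(s_i)$ have length $O(\lambda_n)$.

If $\lambda_n$ has a bounded subsequence, infinitely many of the conjugated maps agree on $H$. They are then injective on $H$, a contradiction. So $\lambda_n\to\infty$. Rescale $T$ by $1/\lambda_n$ and take an ultralimit. This is an action of $H$ on an $\mathbb R$-tree $Y$ in which some $r\in\mc R$ has translation length $1$. If $V\leq H$, then all elements of $V$ are elliptic in $Y$, so $V$ fixes a point.

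Suppose $a,b\in H\cap\ker\omega$ fix an arc of $Y$. Then $h_n(a)$ and $h_n(b)$ translate a segment of length comparable with $\lambda_n$ by $o(\lambda_n)$. So their commutator fixes a point of $T$, and is trivial because it lies in $F$. Hence $[a,b]=1$. Thus arc stabilisers meet $\ker\omega$ in abelian groups. They satisfy the ascending chain condition, because abelian subgroups of $\ker\omega$ are finitely generated.

If $V\not\leq H$, put $H'=H$ and $Y'=Y$. If $V\leq H$, embed $V$ in $W=\SL_m(\Z)$ for some $m\geq3$, and put $H'=H*_VW$. This group acts on the tree $Y'$ obtained by gluing copies of $Y$ along the orbit of a point fixed by $V$, with $W$ fixing that point. Arc stabilisers of $Y'$ are conjugate into those of $Y$, and still satisfy the chain condition.

Apply Theorem \ref{thm:approx} to the minimal subtree of $Y'$. We get a simplicial $H'$-tree in which $r$ is hyperbolic and whose edge stabilisers contain no non-abelian free groups. Their intersections with $H$ are therefore virtually abelian. If $V\leq H$, then $V$ is elliptic in this tree, since $W$ has Serre's property FA. This contradicts the universal ellipticity of $r$.
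\end{proof}

\begin{theorem}\label{thm:vf}
There is an algorithm which, given $V$, $F$, $\chi$ and an instance $L$, computes an orbit-definition of $X(L)$.
\end{theorem}

\begin{proof}
Search for finitely many quotient instances $L_j$ of $L$, each with a certificate, such that $\Sol(L)=\bigcup_j\Sol(L_j)$. The equality can be checked by Theorem \ref{thm:DG}(1), and the search succeeds by Lemma \ref{lem:noeth} and Proposition \ref{prop:cert}. Then $X(L)=\bigcup_jX(L_j)$.

For a terminal certificate use Lemma \ref{lem:terminal}. For the others use \eqref{eq:moves} and \eqref{eq:rec}, calling the algorithm on each $L_j/b$. By condition (1) on certificates, $\Sol(L_j/b)\subsetneq\Sol(L)$. So the recursion tree has no infinite branch, by Lemma \ref{lem:noeth}. It is finitely branching, hence finite.
\end{proof}

\section{Hyperbolic groups}\label{sec:hyp}

\begin{theorem}\label{thm:hyp}
Given a hyperbolic group $G$, a homomorphism $\chi\colon G\to\Z$ and a system of equations with recognisable constraints, one can compute an orbit-definition of
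\[\{(\chi(g_1),\dots,\chi(g_n))\mid(g_1,\dots,g_n)\text{ is a solution}\}.\]
In particular, one can decide whether this set contains a point satisfying given linear equations and inequalities.
\end{theorem}

\begin{proof}
Lift the system to $V$ by Theorem \ref{thm:DG}(2), and pull back $\chi$ and the recognisable constraints along $p$. If $V$ is virtually cyclic, replace it by $V*F_2$ and pull back along the retraction onto $V$. Choose a free normal subgroup $F$ of finite index such that all the constraints are unions of its cosets.

For each lifted system, let $L$ be the quotient of $V*F(X_1,X_2,\dots)$ by its equations, over all its unknowns. Each assignment of values in $V/F$ to the unknowns which satisfies the equations and constraints makes $L$ an instance. The required set is the union of the projections of the corresponding sets $X(L)$. Apply Theorems \ref{thm:vf} and \ref{thm:arith}.
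\end{proof}

The undecidability in the next theorem is due to Ciobanu and Garreta \cite{CG} for the abelianisation. We include a short version of their argument, which goes back to \cite{BS}.

\begin{theorem}\label{thm:dichotomy}
Let $\varphi\colon G\to A$ be an epimorphism from a hyperbolic group onto an abelian group. Then $\DP(G,\varphi)$ is decidable if and only if $A$ has torsion-free rank at most one.
\end{theorem}

\begin{proof}
Write $A=\Z^r\oplus A_0$ with $A_0$ finite, and let $\psi\colon G\to\Z^r$ be the first component of $\varphi$. If $r\leq1$, an equation over $A$ consists of a linear equation in the values of $\psi$ and an equation over $A_0$. Enumerating the values of the unknowns in $A_0$ turns the latter into recognisable constraints, and Theorem \ref{thm:hyp} applies.

Let $r\geq2$. Linear equations in the values of $\psi$ become equations over $A$ after multiplication by $|A_0|$. If $\psi(g)$ is primitive, then $g$ has virtually cyclic centraliser $C(g)$, so $\psi(C(g))=\Z\psi(g)$. Choose $g_1,g_2$ mapping to basis vectors $e_1,e_2$. Using $C(g_1)$, $C(g_2)$ and $C(g_1g_2)$ we can define $\Z e_1$, $\Z e_2$ and the correspondence $ne_1\leftrightarrow ne_2$. Finally, $k=mn$ if and only if there are commuting $y,z\in G$ with $\psi(y)=e_1+me_2$ and $\psi(z)=ne_1+ke_2$. So Hilbert's 10th problem reduces to $\DP(G,\varphi)$.
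\end{proof}

Orbit-definitions coming from different groups can be combined, which gives a consequence for equations without constraints.

\begin{cor}
Let $G_1,\dots,G_k$ be hyperbolic groups with homomorphisms $\chi_i\colon G_i\to\Z$. Let $K\leq G_1\times\dots\times G_k$ be the preimage of a subgroup of $\Z^k$. Then $\DP(K)$ is decidable. This applies, for example, to the Stallings--Bieri kernels of $F_2^k\to\Z$.
\end{cor}

\begin{proof}
Project the system to each factor and apply Theorem \ref{thm:hyp}. Membership of the unknowns in $K$ is an existential linear condition on the values of the $\chi_i$, so Theorem \ref{thm:arith} finishes the proof.
\end{proof}

\section{Conclusions and open questions}

For hyperbolic groups, the decidability of equations with abelian predicates depends only on the first Betti number. With one homomorphism to $\Z$, the parameter of a Dehn twist multiplies a single number, and this only expresses divisibility. With two, the same parameter multiplies two numbers, and this expresses multiplication. Several questions remain.

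\medskip
\noindent{\bf Problem 1.} Does Theorem B hold when inequations in $G$ are allowed?

Our proof does not cover them. The usual way of lifting inequations to a virtually free group uses rational constraints, which are not available here.

\medskip
\noindent{\bf Problem 2.} What is the complexity of $\DP(G,\ab)$ when $b_1(G)=1$?

Our algorithm relies on unbounded searches and on Noetherianity, and gives no explicit bound.

\medskip
\noindent{\bf Problem 3.} Does Theorem A extend to non-elementary toral relatively hyperbolic groups, or to graph products of cyclic groups which are not virtually direct products?

\end{document}
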